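\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\MMS}{\mathrm{MMS}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}

\title{\bfseries Envy-Freeness and Maximin Shares at the Optimal Price\\ for Subadditive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A division of indivisible goods can be judged by the envy it creates, by the share it guarantees to each agent, and by its social welfare. Barman, Bhaskar and Shah showed that envy-freeness up to one good (EF1) costs a factor $\Theta(\sqrt n)$ in welfare for $n$ agents with scaled subadditive valuations. They proved the same bound, separately and for additive valuations, for half of the maximin share (MMS).

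We show that for subadditive valuations a single allocation meets all three goals. It is EF1, it gives every agent a constant fraction of her maximin share, and its welfare is within $O(\sqrt n)$ of the optimum. EF1 can be strengthened to EFX if fewer than $n$ goods are left unallocated, and the welfare guarantee can be exchanged for a constant fraction of the maximum Nash welfare. The share and welfare bounds are optimal up to constant factors. To our knowledge, the best MMS guarantee previously compatible with EF1 for these valuations was $1/n$, and the best without any envy requirement was $\Omega(1/\log^* n)$.
\end{abstract}

\section{Introduction}

How many notions of fairness can one allocation satisfy, and at what cost? For indivisible goods there are two main kinds. The first compares bundles. \emph{Envy-freeness up to one good} (EF1) asks that any envy vanish when some good is deleted from the envied bundle~\cite{Bud,LMMS}, and EFX asks that it vanish whichever good is deleted. The second kind sets a threshold for each agent. Her \emph{maximin share} (MMS) is the value she can secure by splitting the goods into $n$ bundles and taking the worst~\cite{Bud}. The cost of either requirement is measured by the \emph{price of fairness}, the worst-case ratio between the best social welfare without the requirement and with it.

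Barman, Bhaskar and Shah~\cite{BBS} determined this price for one notion of each kind. With every agent's total value scaled to $1$, the price of EF1 is $\Theta(\sqrt n)$ for subadditive valuations, and the price of $\frac12$-MMS is $\Theta(\sqrt n)$ for additive valuations. They asked about maximin shares for more general valuations and about combinations of guarantees.

For subadditive valuations, the two kinds of fairness are far apart. Arrange $n^2$ goods in a square, and let an agent value a set by the largest fraction of a single row that it contains. Her maximin share is $1$. If the $n$ columns are handed out, she envies nobody and yet receives only $1/n$. Known methods that combine envy and share guarantees rely on the principle that much value remains for an agent as long as the others hold bundles she finds poor. The example shows that this principle fails here.

\paragraph{Our contributions.} We prove that there is an absolute constant $\alpha>0$ such that every instance with subadditive valuations has a complete allocation that is both EF1 and $\alpha$-MMS. It also has an EFX and $\alpha$-MMS allocation that omits fewer than $n$ goods (Theorem~\ref{thm:fair}). These allocations can be chosen with welfare at least $\OPT/(19\sqrt n)$ for scaled valuations, and at least $\OPT/(2n+1)$ in general (Theorem~\ref{thm:price}). Thus, up to constants, both kinds of fairness together cost no more than EF1 alone. Alternatively, the allocations can be chosen with a constant fraction of the maximum Nash welfare (Theorem~\ref{thm:nash}).

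Little more can be asked, apart from better constants. The welfare bounds are tight already for additive valuations~\cite{BBS,BLMS}, and $\alpha$ cannot exceed $1/2$~\cite{GHSSY}. Complete EFX allocations need not exist for these valuations~\cite{EFXno}, nor need allocations that are EF1 and Pareto optimal~\cite{MS}. Our constant $\alpha$ is very small, and we have not tried to optimize it. Unlike the results of~\cite{BBS}, ours come with no polynomial-time algorithm.

The proof offers the agents a menu of disjoint sets, from which a stable matching produces an EFX allocation. A set designed for one agent may be taken by another, so some agents need many sets, and which agents these are depends on the menu. We resolve this circularity with a fixed-point argument. That argument needs a whole family of menus, one for every way of dividing the offers among the agents, in which neighboring menus fit together. We obtain the family from randomized bids for the goods, and we show that one list of bids serves all of the exponentially many divisions at once.

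\paragraph{Related work.} For subadditive valuations, Ghodsi et al.~\cite{GHSSY} guaranteed an $\Omega(1/\log m)$ fraction of the maximin share, where $m$ is the number of goods. Later work reached $\Omega(1/\log\log n)$~\cite{SS,FeiMulti} and then $\Omega(1/\log^* n)$~\cite{LS}. The last paper states the existence of a constant guarantee as open; Theorem~\ref{thm:fair} implies one. These bounds come with no envy guarantee.

For additive valuations, Chaudhury et al.~\cite{CKMS} combined partial EFX with an MMS guarantee, and Akrami and Rathi~\cite{AR} combined partial EFX or complete EF1 with $\frac23$-MMS. Feige~\cite{FeiRes} extended this approach to monotone valuations through the residual maximin share, which can be a factor $n$ below the maximin share in examples like the one above. On the efficiency side, the price of partial EFX is known for additive valuations~\cite{LLLTT}, and partial EFX is compatible with half of the maximum Nash welfare for subadditive valuations~\cite{BS}.

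We borrow several ideas. Obtaining EFX by shrinking the sets of a fixed partition is due to Caragiannis, Gravin and Huang~\cite{CGH}; we implement it by deferred acceptance with contracts~\cite{GS,HM}. Bidding against independent copies of one's competition comes from the mirror lemma of Correa and Cristi~\cite{CC}, and is related to Feige's rounding~\cite{Fei09}. Deriving prices from a game with constrained marginals follows D\"utting, Kesselheim and Lucier~\cite{DKL}. Our tail bound uses the planting technique from proofs of the spread lemma~\cite{ALWZ,MNSZ}. The topological step is in the spirit of Aharoni and Haxell~\cite{AH} and uses shifted grids as in Ostrand~\cite{Ost}. The welfare analysis adapts the two-case argument of~\cite{BBS}.

\section{Preliminaries}

There are $n$ agents and $m$ goods, and $[k]=\{1,\dots,k\}$.

\paragraph{Valuations.} Agent $i$ has a monotone valuation $v_i:2^{[m]}\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. All valuations are \emph{subadditive}: $v_i(S\cup T)\le v_i(S)+v_i(T)$. They are \emph{scaled} if $v_i([m])=1$ for every $i$.

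\paragraph{Allocations and welfare.} A \emph{partial allocation} $A=(A_1,\dots,A_n)$ consists of disjoint sets of goods. It is \emph{complete} if it uses every good. Its social welfare is $\SW(A)=\sum_i v_i(A_i)$, and its Nash welfare is $(\prod_i v_i(A_i))^{1/n}$. The maximum social welfare is $\OPT$.

\paragraph{Fairness.} Let $\MMS_i$ be the maximum of $\min_k v_i(P_k)$ over all partitions $(P_1,\dots,P_n)$ of $[m]$.

\begin{definition}
A partial allocation $A$ is \emph{$\alpha$-MMS} if $v_i(A_i)\ge\alpha\MMS_i$ for all $i$. It is \emph{EFX} if $v_i(A_i)\ge v_i(A_j\setminus\{g\})$ for all $i,j$ and all $g\in A_j$. It is \emph{EF1} if, for all $i,j$ with $A_j\neq\emptyset$, this inequality holds for some $g\in A_j$.
\end{definition}

\paragraph{Tools.} We use Hoeffding's inequality, the minimax theorem, and the Knaster--Kuratowski--Mazurkiewicz (KKM) lemma. The KKM lemma says that closed subsets $C_j$ of a simplex $\{x\ge0:\sum_j x_j=s\}$ have a common point if every $x$ in the simplex belongs to some $C_j$ with $x_j>0$. We also use two known procedures, which apply to all monotone valuations.

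\begin{lemma}[\cite{CKMS,LMMS}]\label{lem:known}
Each of the following can be done without lowering any agent's value.
\begin{enumerate}
\item A partial EFX allocation can be turned into one that omits fewer than $n$ goods and in which no agent prefers the set of omitted goods to her bundle.
\item A partial EF1 allocation can be turned into a complete EF1 allocation.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cut}
If $v_i(S)\ge(2k-1)t$ and every good in $S$ is worth less than $t>0$, then $S$ contains $k$ disjoint sets, each worth at least $t$.
\end{lemma}
\begin{proof}
An inclusion-minimal subset worth at least $t$ is worth less than $2t$. Removing it lowers the value of the rest by less than $2t$, so we can remove such a subset $k$ times.
\end{proof}

\section{Combining Envy-Freeness with Maximin Shares}

We fix the constants
\[
L=2^{14},\qquad \beta=\frac1{2L^2},\qquad D=128L^4,\qquad \alpha=\frac1{256D}=2^{-71}.
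\]

\begin{theorem}\label{thm:fair}
Every instance with subadditive valuations has a partial allocation that is EFX and $\alpha$-MMS and omits fewer than $n$ goods. It also has a complete allocation that is EF1 and $\alpha$-MMS.
\end{theorem}

We prove a stronger statement, which leaves about half of the goods free for improving welfare.

\begin{lemma}\label{lem:main}
Assign distinct goods to some of the agents. Let $e_i$ be the value of agent $i$'s good to her, or $0$ if she has none. There is a set $H$ of at most $n$ goods such that a uniformly random subset $M_2$ of $[m]\setminus H$ has the following property with probability greater than $1/2$. For every family $\mathcal E$ of disjoint nonempty subsets of $M_2$, there is a partial EFX allocation $A$ such that
\begin{enumerate}
\item $v_i(A_i)\ge\max\{\alpha\MMS_i,\,e_i\}$ for every agent $i$, and
\item at most $n$ members of $\mathcal E$ are \emph{envied}, where $K$ is envied if $v_i(K)>v_i(A_i)$ for some $i$.
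\end{enumerate}
\end{lemma}

\subsection{Reserving Single Goods}

Let $\tau_i=\alpha\MMS_i$. A set $S$ is \emph{acceptable} to $i$ if $v_i(S)\ge\tau_i$ and $v_i(S)>0$. From the assignment in Lemma~\ref{lem:main}, keep the pairs in which the good is acceptable to its agent. Extend them to a maximal matching of agents to acceptable goods. Let $H$ be the set of matched goods; each is \emph{reserved} for its agent.

Let $V$ be the set of agents who have no reserved good and have $\MMS_i>0$, and put $u=|V|$. By maximality, every good acceptable to an agent $j\in V$ lies in $H$. Define $r_j$ so that exactly $n-r_j$ goods are acceptable to $j$. Then
\[
r_j\ge n-|H|\ge u .
\]
Put each good outside $H$ into $M_1$ or $M_2$, independently and uniformly at random.

\begin{lemma}\label{lem:pieces}
With probability greater than $1/2$, every $j\in V$ has $4Dr_j$ disjoint subsets of $M_1$, each worth at least $2\tau_j$ to her.
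\end{lemma}
\begin{proof}
Choose $r_j$ bundles of $j$'s maximin partition that contain no acceptable good. The set $H$ has at most $r_j$ goods that are unacceptable to $j$, so at least half of these bundles contain at most one good of $H$. After deleting that good, such a bundle is still worth $(1-\alpha)\MMS_j$ or more. By Lemma~\ref{lem:cut}, it contains $1/(8\alpha)$ disjoint sets worth at least $4\tau_j$. This gives at least $r_j/(16\alpha)=16Dr_j$ disjoint sets outside $H$.

By subadditivity and symmetry, each of these sets keeps half of its value in $M_1$ with probability at least $1/2$. These events are independent. By Hoeffding's inequality, fewer than a quarter of them occur with probability at most $e^{-2Dr_j}\le e^{-2Du}$. A union bound over the $u$ agents finishes the proof.
\end{proof}

From now on, fix a split $(M_1,M_2)$ as in Lemma~\ref{lem:pieces}, and call the sets it provides the \emph{pieces} of $j$. Let $b_j=\lceil r_j/u\rceil$. Since $ub_j\le2r_j$, we can form $Du$ disjoint \emph{groups}, each consisting of $2b_j$ pieces of $j$.

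\subsection{From Menus to EFX Allocations}

A \emph{menu} is a family $\F$ of disjoint nonempty sets of goods, called \emph{lots}. All our menus contain the lot $\{g\}$ for every $g\in H$. A \emph{request} is a pair $(i,S)$ such that $S$ is acceptable to $i$ and is contained in a lot.

We fix two kinds of orders, independently of the menu. Each agent ranks all sets strictly, consistently with her valuation. There is also a strict priority order on all pairs $(i,S)$, in which smaller sets come first. If $g$ is reserved for $i$, then $(i,\{g\})$ precedes every other pair with the set $\{g\}$.

Given a menu, run deferred acceptance. While some agent holds nothing and has an untried request, the lowest-numbered such agent submits her favorite untried request. The lot containing it keeps the new request or the one it currently holds, whichever has higher priority, and rejects the other. The requests held at the end form a partial allocation $A(\F)$. An agent is \emph{served} if she holds a request at the end, and a lot is \emph{vacant} if it holds none.

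\begin{lemma}\label{lem:menu}
Let $A=A(\F)$.
\begin{enumerate}
\item If a vacant lot $K$ is acceptable to $i$, then $i$ is served and $v_i(A_i)\ge v_i(K)$.
\item If $g$ is reserved for $i$, then $v_i(A_i)\ge v_i(g)$.
\item If $v_i(A_i)\ge\tau_i$ for all $i$, then $A$ is EFX.
\item If $\F\subseteq\F'$ are menus, then every agent served under $\F$ is served under $\F'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $(i,S)$ is a request and that $i$ is unserved or ranks $S$ above $A_i$. Then the request was submitted and rejected. The priority of the request held by a lot only rises, so
\begin{equation}\label{eq:stable}
\text{the lot containing $S$ ends with a request of higher priority than $(i,S)$.}
\end{equation}
This proves the first two claims. For the third, suppose $v_i(A_j\setminus\{g\})>v_i(A_i)$. Then $(i,A_j\setminus\{g\})$ is a request of higher priority than $(j,A_j)$, contrary to~\eqref{eq:stable}.

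For the fourth claim, we show that no request of $A$ is rejected in the run on $\F'$. Otherwise, consider the first such rejection: a lot $K$ rejects $(i,A_i)$ in favor of $(i',S)$, where $i'\ne i$. If $i'$ is served in $A$, then $A_{i'}$ lies in a different lot and has not yet been rejected, so she ranks $S$ above $A_{i'}$. Hence, whether or not $i'$ is served in $A$, statement~\eqref{eq:stable} shows that $(i,A_i)$ has higher priority than $(i',S)$. This is a contradiction.
\end{proof}

It remains to find a menu that serves all of $V$. Until Section~\ref{sec:proof}, assume $u\ge1$.

\subsection{Robust Bids}

Choose a positive integer $h$ with $m2^{-h}\le1/(3L)$. A \emph{score vector} is a map $y:[m]\to\{0,\dots,h\}$. A \emph{bid} of agent $j\in V$ consists of one of her groups and a score vector $z$ that is zero outside the pieces of that group. We denote the bid by $z$ as well.

Against a score vector $y$, the bid \emph{wins} the goods with $z(g)>y(g)$. It \emph{succeeds} if, in at least $b_j$ of its $2b_j$ pieces, the goods won are worth at least $\tau_j$ to $j$. Otherwise it \emph{fails}. Lowering $y$ cannot turn success into failure.

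High scores will be costly. Let $\omega(0)=0$ and $\omega(s)=2^s$ for $s\ge1$. For a probability vector $p$ on the goods, write
\[
p(y)=\sum_g p(g)\,\omega(y(g)).
\]
If $y$ is the pointwise maximum of $z_1,\dots,z_k$, then $p(y)\le p(z_1)+\dots+p(z_k)$. The maximum of an empty collection is the zero vector.

\begin{lemma}\label{lem:bids}
For every $j\in V$ there are a distribution $\mathcal D_j$ over her bids and a probability vector $p_j$ such that
\begin{enumerate}
\item $\E_{z\sim\mathcal D_j}[\omega(z(g))]\le6L/(Du)$ for every good $g$, and
\item for every score vector $y$ with $p_j(y)\le1$, a bid drawn from $\mathcal D_j$ fails against $y$ with probability at most $1/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a distribution $\mathcal Y$ over score vectors \emph{admissible} if $\E_{y\sim\mathcal Y}[\omega(y(g))]\le1$ for every $g$. We first construct a good response to a given admissible $\mathcal Y$.

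Draw $y_1,\dots,y_{3L}$ independently from $\mathcal Y$, and regard $y_1$ as the opponent. Choose one of the $Du$ groups uniformly at random, and on its pieces set
\[
z(g)=\min\Bigl\{h,\ 1+\max_{k\ge2}y_k(g)\Bigr\}.
\]
This bid is independent of $y_1$. A good lies in the chosen group with probability at most $1/(Du)$, and $\omega(z(g))\le2+2\sum_{k\ge2}\omega(y_k(g))$. So the bid satisfies property~1.

Let $G_k=\{g:y_k(g)\le\max_{l\ne k}y_l(g)\}$. Any two of these sets cover $[m]$. A piece $B$ is worth at least $2\tau_j$, so by subadditivity at most one index $k$ has $v_j(B\cap G_k)<\tau_j$. By symmetry, this happens for $k=1$ with probability at most $1/(3L)$. By Markov's inequality, it happens for more than half of the chosen pieces with probability at most $2/(3L)$.

The bid wins every good of $G_1$ in its pieces unless $y_1$ takes the value $h$ somewhere. The latter event has probability at most $m2^{-h}\le1/(3L)$. Thus the bid fails with probability at most $1/L$.

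The admissible distributions form a polytope, as do the bid distributions with property~1, and the failure probability is bilinear. By the minimax theorem, a single distribution $\mathcal D_j$ with property~1 fails with probability at most $1/L$ against every admissible distribution.

Call $y$ \emph{bad} if $\mathcal D_j$ fails against it with probability greater than $1/L$. If no vector is bad, any $p_j$ will do. Otherwise, no distribution over bad vectors is admissible, so each such distribution has $\max_g\E[\omega(y(g))]>1$. A second application of the minimax theorem gives a probability vector $p_j$ with $p_j(y)>1$ for every bad $y$. This is property~2.
\end{proof}

\subsection{One List of Bids for All Demands}

We do not know in advance how many bids each agent will need, so we prepare a list for each. A \emph{slot} is a pair $(j,\ell)$ with $j\in V$ and $\ell\in[9u]$. It will hold one bid of agent $j$. For $a\in\mathbb R_{\ge0}^V$, write $|a|=\sum_j a_j$ and let $I(a)$ be the set of slots $(j,\ell)$ with $\ell\le a_j$. A bid $z$ is \emph{$a$-cheap} if
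\[
\sum_{j\in V}a_j\,p_j(z)\le\beta .
\]
If $a\le a'$, then $I(a)\subseteq I(a')$, and every $a'$-cheap bid is $a$-cheap.

A \emph{demand} is a vector $c\in\mathbb Z_{\ge0}^V$ with $4u\le|c|\le6u$. Let $c^+$ be obtained by adding $3$ to every coordinate of $c$.

\begin{definition}
A slot in $I(c)$ is \emph{safe for $c$} if its bid is $c^+$-cheap and succeeds against the pointwise maximum of the $c$-cheap bids in the other slots of $I(c^+)$.
\end{definition}

\begin{lemma}\label{lem:list}
The slots can be filled so that, for every demand $c$, more than half of the slots in $I(c)$ are safe for $c$.
\end{lemma}

With random bids, each slot is likely to be safe. However, these events are dependent, and there are exponentially many demands. We obtain an exponential tail bound from the fact that Lemma~\ref{lem:bids} holds against arbitrary cheap opponents, including opponents drawn conditionally on the bad event.

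\begin{proof}
Fill each slot $(j,\ell)$ with an independent sample from $\mathcal D_j$. Fix a demand $c$ and put $N=|c|$, so that $|c^+|\le\min\{2N,9u\}$. Let $\mathcal B$ be the event that at least $N/2$ slots of $I(c)$ are unsafe. We claim that
\begin{equation}\label{eq:tail}
\Pr[\mathcal B]\le2\cdot16^{-N}.
\end{equation}
At most $2^{N+u}\le4^N$ demands have sum $N$, and $\sum_{N\ge4}2\cdot4^{-N}<1$. So~\eqref{eq:tail} implies the lemma. To prove it, we may assume $\Pr[\mathcal B]>0$.

\emph{Planting.} A \emph{pool} lists $L$ bids for each slot of $I(c^+)$. A \emph{selection} picks one of the $L$ positions in each of these slots. For a pool $\Omega$, let $\psi(\Omega)$ be the fraction of selections whose bids satisfy $\mathcal B$.

Generate a random pool as follows. Draw one bid per slot, conditioned on $\mathcal B$, and place each of these \emph{planted} bids in a uniformly random position of its slot. Fill the other positions with independent \emph{fresh} bids from the appropriate distributions $\mathcal D_j$. Let $\Pr^*$ denote the resulting law. Averaging over the planted positions shows that the probability of $\Omega$ under $\Pr^*$ is $\psi(\Omega)/\Pr[\mathcal B]$ times its probability when all bids are fresh. Hence, for every $s\ge0$,
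\begin{equation}\label{eq:plant}
\Pr{}^*[\psi(\Omega)\le s]\le \frac{s}{\Pr[\mathcal B]}.
\end{equation}

\emph{Marking.} Mark a position in a slot of $I(c)$ if its bid is not $c^+$-cheap, or if it fails against the maximum of the $c$-cheap bids in all other positions of the pool. If a slot is unsafe in some selection, then its selected position is marked.

Let $y$ be the maximum of all $c$-cheap bids in the pool. The pool has at most $2LN$ bids, so
\[
\sum_j c_j\,p_j(y)\le2LN\beta=N/L .
\]
Call $j$ \emph{crowded} if $p_j(y)>1$. Then at most $N/L$ slots of $I(c)$ belong to crowded agents. Every marked position falls into one of four classes.
\begin{enumerate}
\item Its bid is planted. There are $N$ such positions.
\item Its agent is crowded. There are at most $N$ such positions.
\item Its bid is fresh and not $c^+$-cheap. By property~1 of Lemma~\ref{lem:bids} and Markov's inequality, a fresh bid has this defect with probability at most
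\[
\frac{9u}{\beta}\cdot\frac{6L}{Du}=\frac{108L^3}{D}\le\frac1L .
\]
\item Its bid is fresh and fails, and its agent $j$ is not crowded. Then the opposing maximum $y'\le y$ has $p_j(y')\le1$. A fresh bid is independent of its opposing maximum, so by property~2 this has probability at most $1/L$.
\end{enumerate}
The slots of $I(c)$ contain fewer than $LN$ fresh bids. The expected number of marked positions is therefore at most $4N$. With probability at least $1/2$ under $\Pr^*$, at most $8N$ positions are marked.

\emph{Counting selections.} Fix a pool with at most $8N$ marked positions. A uniformly random selection picks marked positions independently across slots, and it picks at most $8N/L$ of them in expectation. To satisfy $\mathcal B$, it must pick at least $k=\lceil N/2\rceil$. Thus
\[
\psi(\Omega)\le\frac{(8N/L)^k}{k!}\le\Bigl(\frac{16e}{L}\Bigr)^{k}\le256^{-k}\le16^{-N}.
\]
Taking $s=16^{-N}$ in~\eqref{eq:plant} gives $1/2\le16^{-N}/\Pr[\mathcal B]$, which is~\eqref{eq:tail}.
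\end{proof}

\subsection{Choosing the Menu}

Fix bids as in Lemma~\ref{lem:list}, and write $z_\iota$ for the bid in slot $\iota$.

\begin{lemma}\label{lem:kkm}
Let $\F_0$ be a menu whose lots avoid $M_1$. Then some menu $\F\supseteq\F_0$ serves every agent in $V$.
\end{lemma}
\begin{proof}
We attach a menu $\F(x)$ to each point of the simplex $X=\{x\in\mathbb R_{\ge0}^V:|x|=6u\}$. Roughly, $x_j$ is the number of bids placed by $j$.

\emph{Tiles.} Number the slots from $1$ to $Q=9u^2$. The \emph{gaps} of the $q$th slot are the open intervals
\[
\Bigl(k+\frac{q-1}{Q},\ k+\frac qQ\Bigr),\qquad k\in\mathbb Z .
\]
Deleting them from $[0,6u]$ leaves finitely many disjoint closed intervals, possibly degenerate, each of length less than $1$. A \emph{tile} of the slot is a product of such intervals, one for each coordinate in $V$. Tiles of the same slot are disjoint. Gaps of different slots are disjoint, so each coordinate of a point lies in a gap of at most one slot. Hence every $x\in X$ lies in a tile of all but at most $u$ slots.

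Consider a tile of a slot $\iota=(j,\ell)$, with lower corner $a$ and upper corner $a'$. Call it \emph{active} if $\iota\in I(a)$ and $z_\iota$ is $a'$-cheap. For an active tile, let $y$ be the maximum of the $a$-cheap bids in $I(a')\setminus\{\iota\}$. For each piece $B$ of the bid $z_\iota$, the tile \emph{offers} the set
\[
\{g\in B:z_\iota(g)>y(g)\},
\]
provided that this set is acceptable to $j$. Let $\F(x)$ consist of $\F_0$ and all sets offered by active tiles containing $x$.

\emph{$\F(x)$ is a menu.} Offered sets lie in $M_1$, and those offered by one tile lie in different pieces. Now take two active tiles containing $x$. They belong to different slots $\iota$ and $\kappa$; let their corners be $a\le a'$ and $d\le d'$. Since $d\le x\le a'$, we have $\kappa\in I(d)\subseteq I(a')$. Since $a\le x\le d'$, the $d'$-cheap bid $z_\kappa$ is $a$-cheap. So every good offered by the first tile satisfies $z_\iota(g)>z_\kappa(g)$. Symmetrically, every good offered by the second satisfies $z_\kappa(g)>z_\iota(g)$. No good is offered by both.

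\emph{Closedness.} Let $C_j$ be the set of $x\in X$ such that $j$ is served under $\F(x)$. There are finitely many tiles and they are closed, so $\F(x')\subseteq\F(x)$ for all $x'$ sufficiently close to $x$. By part~4 of Lemma~\ref{lem:menu}, if $j$ is unserved at $x$, then she is unserved near $x$. Thus $C_j$ is closed.

\emph{Many lots are offered.} Fix $x\in X$ and set $c_j=\max\{\lfloor x_j\rfloor-1,0\}$. Then $x_j-2\le c_j\le x_j$, so $c$ is a demand. The corners of every tile containing $x$ satisfy
\[
c\le a\le a'\le c^+ .
\]
More than $2u$ slots are safe for $c$, and more than $u$ of them have a tile containing $x$. Let $\iota=(j,\ell)$ be such a slot. Its tile is active, because $\iota\in I(c)\subseteq I(a)$ and $z_\iota$ is $c^+$-cheap. Every $a$-cheap bid in $I(a')$ is a $c$-cheap bid in $I(c^+)$, so $z_\iota$ succeeds against the vector $y$ of this tile. The tile therefore offers at least $b_j\ge r_j/u$ lots acceptable to $j$. Moreover, $x_j\ge c_j\ge1$.

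\emph{Some agent with $x_j>0$ is served.} Suppose not, and let $j^*$ minimize $r_j$ among the agents with $x_j>0$. The $n-r_{j^*}$ goods acceptable to $j^*$ are singleton lots of $\F_0$. By part~1 of Lemma~\ref{lem:menu}, none of them is vacant. Each agent occupies at most one lot and $j^*$ occupies none, so at most $r_{j^*}-1$ other lots are occupied.

By the previous step, the tiles offer more than $u\cdot r_{j^*}/u=r_{j^*}$ lots, each acceptable to an agent with $x_j>0$. One of these lots is vacant, so the corresponding agent is served. This is a contradiction.

The KKM lemma now gives a point $x\in\bigcap_{j\in V}C_j$, and $\F(x)$ is the required menu.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fair}}\label{sec:proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Suppose that the event of Lemma~\ref{lem:pieces} holds, and let $\mathcal E$ be given. Let $\F_0$ consist of $\mathcal E$ and the singletons of $H$. Take the menu $\F$ from Lemma~\ref{lem:kkm}, or $\F=\F_0$ if $V$ is empty, and let $A=A(\F)$.

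Every agent has $v_i(A_i)\ge\tau_i$. Indeed, agents in $V$ are served, agents with a reserved good are covered by part~2 of Lemma~\ref{lem:menu}, and all others have $\tau_i=0$. By part~3 of that lemma, $A$ is EFX.

If the good initially assigned to $i$ is acceptable to her, then it is reserved for her, and $v_i(A_i)\ge e_i$. Otherwise $e_i\le\tau_i\le v_i(A_i)$.

Finally, an envied lot is acceptable to the agent who envies it, so by part~1 it is not vacant. At most $n$ lots are occupied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fair}]
Apply Lemma~\ref{lem:main} with the empty assignment and $\mathcal E=\emptyset$. Part~1 of Lemma~\ref{lem:known} gives the partial allocation, and part~2 gives the complete one.
\end{proof}

\section{Price of Envy-Freeness and Maximin Shares Together}

\begin{theorem}\label{thm:price}
The allocations in Theorem~\ref{thm:fair} can be chosen with social welfare at least $\OPT/(2n+1)$. For scaled valuations, they can be chosen with social welfare at least $\OPT/(19\sqrt n)$. Hence the price of being both EF1 and $\alpha$-MMS is $\Theta(\sqrt n)$ for scaled subadditive valuations and $\Theta(n)$ for unscaled ones.
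\end{theorem}

As in~\cite{BBS}, we use one allocation when the optimum is small and another when it is large.

\subsection{An Absolute Welfare Guarantee}

\begin{lemma}\label{lem:abs}
There is a partial allocation $A$ that is EFX and $\alpha$-MMS and has $\SW(A)\ge\frac1{2n+1}\sum_i v_i([m])$.
\end{lemma}
\begin{proof}
Let $T_i$ be the sum of the individual values of agent $i$'s $n$ best goods, or of all goods if $m<n$. Let the agents pick one good each in uniformly random order. The $k$th picker obtains at least her $k$th best good, if $k\le m$. So some assignment has $\sum_i e_i\ge\frac1n\sum_iT_i$.

Apply Lemma~\ref{lem:main} to this assignment with $\mathcal E=\emptyset$, followed by part~1 of Lemma~\ref{lem:known}. The result $A$ has $\sum_iT_i\le n\,\SW(A)$. Delete one good from each nonempty bundle. What remains of each bundle is worth at most $v_i(A_i)$ to agent $i$, and so is the set of omitted goods. By subadditivity,
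\[
v_i([m])\le(n+1)\,v_i(A_i)+T_i .
\]
Summing over $i$ proves the lemma.
\end{proof}

\subsection{The Case of High Optimal Welfare}

\begin{lemma}\label{lem:high}
For scaled valuations, there is a partial allocation $A$ that is EFX and $\alpha$-MMS and satisfies $\OPT\le10\sqrt n\,\SW(A)+3\sqrt n$.
\end{lemma}
\begin{proof}
Let $W$ maximize social welfare, and put $s=\lceil\sqrt n\rceil$. Assign to each agent with $W_i\ne\emptyset$ her best good in $W_i$, and take $H$ from Lemma~\ref{lem:main}. By subadditivity and symmetry,
\[
\sum_i v_i(W_i\setminus H)\le2\sum_i v_i(W_i\cap M_2)
\]
with probability at least $1/2$. Fix a set $M_2$ that satisfies this inequality and has the property in Lemma~\ref{lem:main}.

Let $t_i=v_i(W_i\cap M_2)/(2s)$. For each agent with $t_i>e_i$, use Lemma~\ref{lem:cut} to find $s$ disjoint subsets of $W_i\cap M_2$, each worth at least $t_i$. Let $\mathcal E$ consist of all these sets, and let $A$ be the resulting allocation.

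We have $v_i(A_i)\ge t_i$ unless $t_i>e_i$ and all $s$ sets of agent $i$ are envied. There are at most $n/s\le\sqrt n$ such agents, and each has total value $1$. Therefore
\[
\sum_i v_i(W_i\cap M_2)\le2s\,\SW(A)+\sqrt n .
\]
Similarly, at most $\sqrt n$ agents have $|W_i\cap H|>s$. Every other agent has $v_i(W_i\cap H)\le se_i\le s\,v_i(A_i)$, so
\[
\sum_i v_i(W_i\cap H)\le s\,\SW(A)+\sqrt n .
\]
Together these give $\OPT\le5s\,\SW(A)+3\sqrt n$. Finally, $s\le2\sqrt n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:price}}

\begin{proof}
Since $\OPT\le\sum_i v_i([m])$, Lemma~\ref{lem:abs} gives the first bound. For scaled valuations, let $A$ be the better of the allocations from Lemmas~\ref{lem:abs} and~\ref{lem:high}. Then $\SW(A)\ge n/(2n+1)\ge1/3$, so
\[
\OPT\le10\sqrt n\,\SW(A)+3\sqrt n\le19\sqrt n\,\SW(A).
\]
Lemma~\ref{lem:known} converts these allocations to the two forms in Theorem~\ref{thm:fair} without loss.

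For the lower bounds, the price of EF1 alone is $\Omega(\sqrt n)$ for scaled additive valuations~\cite{BLMS} and $\Omega(n)$ for unscaled additive valuations~\cite{BBS}.
\end{proof}

\section{Nash Welfare}

One allocation cannot always approximate both social and Nash welfare. Take $n$ goods and additive valuations. Agent~$1$ values only good~$1$, at $1$, and agent $i\ge2$ values good $i-1$ at $1-\varepsilon$ and good $i$ at $\varepsilon$. Positive Nash welfare forces each agent $i$ to receive good $i$. The social welfare is then $1+(n-1)\varepsilon$, while $\OPT\ge(n-1)(1-\varepsilon)$. We can, however, choose which of the two objectives to approximate.

\begin{theorem}\label{thm:nash}
The allocations in Theorem~\ref{thm:fair} can be chosen with Nash welfare at least an absolute constant times the maximum Nash welfare.
\end{theorem}
\begin{proof}
Let $W$ maximize Nash welfare. We may assume $w_i=v_i(W_i)>0$ for all $i$. Assign to each agent her best good in $W_i$, so that $e_i>0$, and take $H$ from Lemma~\ref{lem:main}.

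Put $t_{i,k}=w_i/(8k^2)$, and let $K_i$ be the number of positive integers $k$ with $t_{i,k}>e_i$. For $k=1,\dots,K_i$, remove from $W_i$ an inclusion-minimal set $P_{i,k}$ worth at least $t_{i,k}$. This set is worth less than $2t_{i,k}$. Since $\sum_k2t_{i,k}<w_i/2$, the rest is always worth more than $w_i/2$, and the process can continue.

Call $P_{i,k}$ \emph{lost} if it avoids $H$ and $v_i(P_{i,k}\cap M_2)<t_{i,k}/2$. These events are independent, and each has probability at most $1/2$. Let
\[
d_i=\max_{0\le k\le K_i}\Bigl(\bigl|\{l\le k:P_{i,l}\text{ is lost}\}\bigr|-\tfrac34k\Bigr).
\]
Then $d_i\ge0$, and Hoeffding's inequality gives $\E[d_i]\le\sum_{k\ge1}ke^{-k/8}\le64$. So $\sum_id_i\le128n$ with probability at least $1/2$. Fix a set $M_2$ that satisfies this bound and has the property in Lemma~\ref{lem:main}.

Let $\mathcal E$ consist of the sets $P_{i,k}\cap M_2$ for which $P_{i,k}$ avoids $H$ and is not lost, and let $A$ be the resulting allocation. Let $s_i$ count the sets $P_{i,k}$ that meet $H$ or yield an envied member of $\mathcal E$. Then $\sum_is_i\le2n$.

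Let $k_i$ be the first index for which $P_{i,k}$ yields an unenvied member of $\mathcal E$, or $K_i+1$ if there is none. In the second case $e_i\ge t_{i,k_i}$. So in both cases
\[
v_i(A_i)\ge\frac{t_{i,k_i}}2=\frac{w_i}{16k_i^2}.
\]
Each earlier set is lost or is counted by $s_i$, so $k_i-1\le s_i+d_i+\frac34(k_i-1)$. Hence $\sum_ik_i\le n+4\cdot130n=521n$. By the inequality of arithmetic and geometric means, $A$ has at least a $1/(16\cdot521^2)$ fraction of the maximum Nash welfare. Lemma~\ref{lem:known} finishes the proof.
\end{proof}

\section{Discussion}

For subadditive valuations, envy-based and share-based fairness can be had together, at the same asymptotic price as EF1 alone. Three questions remain.
\begin{enumerate}
\item What is the largest MMS fraction compatible with EF1? Our proof gives a tiny constant, while the upper bound we know is $1/2$ and does not use envy.
\item Can such allocations be found efficiently with demand queries, given the agents' maximin partitions? Our construction solves games of exponential size and then invokes the KKM lemma.
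\item For additive valuations, is EF1 together with Pareto optimality compatible with a constant MMS guarantee, or with a price of $O(\sqrt n)$? The price question was raised in~\cite{BBS}, and our methods do not address it.
\end{enumerate}

\end{document}
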